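\documentclass[paper=letter,fontsize=10pt,leqno]{scrartcl}
\usepackage[body={5.7in,7.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{sectsty}
\allsectionsfont{\centering\normalfont\scshape}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Jp}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Err}{Err}

\title{\normalfont\huge Entropy Production in Homogeneous Reversible Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\begin{center}Abstract\end{center}
{\small We study whether a homogeneous reversible particle system on $\Z^d$ can have an irreversible steady state. For conservative dynamics we show that it can. In every sufficiently high dimension we construct a lattice gas with finitely many species and translation invariant, finite range, symmetric rates, positive for all nearest neighbor exchanges, that has a stationary measure with positive entropy production rate. This measure is not a canonical Gibbs measure, so the analogue of the Holley--Stroock theorem fails for such gases. It is a limit of steady states driven by thermostats of vanishing strength. The proof combines a local form of Clausius' relation between entropy production and heat with a weighted estimate for the hydrodynamic equation.}
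\end{abstract}

\section{Introduction}

\emph{Model and results.} A finite irreducible Markov chain in detailed balance has one steady state, and that state produces no entropy. The corresponding statement for an infinite system is that every stationary measure of a reversible local dynamics is a Gibbs measure. Holley and Stroock \cite{HS} proved it for spin flips in dimensions one and two. Whether it holds in higher dimensions is a long-standing question, recorded for spin flips as Problem IV.7.1 of \cite{Li}. Our subject is this question for conservative dynamics, that is, for lattice gases.

We show that the answer is negative even for homogeneous gases at infinite temperature. The rates in our example are translation invariant, of finite range and symmetric, and every nearest neighbor exchange has positive rate. Nevertheless the gas has a stationary measure that produces entropy. Far from the origin its densities depend on the direction, and no reservoir, field or defect sustains them.

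The example uses several species, simultaneous jumps, and a large dimension that we have not computed. It does not decide the spin flip problem, the case of one species, or the case $d=3$.

\emph{Main technical issues.} We adapt the definition of entropy production used by Chumley and Feres \cite{CF} for random billiards. They compare the laws of forward and backward pairs of states, and use reciprocity with respect to a local equilibrium of varying temperature to reduce entropy production to Clausius' sum of heat over temperature. Here a varying chemical potential is analogous to the temperature. We attach to each site a thermostat of Maxwell--Smoluchowski type, write the Clausius relation in each finite box, and then switch the thermostats off.

Three difficulties arise. First, the hydrodynamic equation must have a bounded nonconstant steady solution, which we take close to a multiple of $x/|x|$. Second, this equation must be realized exactly by nonnegative reversible rates. Third, the singular point of the profile must not wander away as the thermostats are removed. A displacement of order one changes the profile at distance $R$ by only $R^{-1}$, so the profile has to be controlled more accurately than that. The Clausius relation gives errors of order almost $R^{-2}$. We design the equation so that a perturbation of size $\epsilon$ at distance $R$ has size at most $C\epsilon(R/r)^{1.85}$ at distance $r<R$. The proof rests on the inequality $1.85<2$.

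\emph{Related work.} Holley \cite{Ho} showed that translation invariant stationary measures of stochastic Ising models are Gibbs. The theorem of \cite{HS} removes translation invariance when $d\le2$, and it was extended to periodic orbits in \cite{JK}. For lattice gases, translation invariant measures are treated by Georgii \cite{Ge}, and dimensions one and two by Vanheuverzwijn \cite{Va}. For the translation invariant symmetric exclusion process, all stationary measures are exchangeable in every dimension \cite[Chapter VIII]{Li}.

In the other direction, the closest work is that of Lammers and Toninelli \cite{LT}. They found an irreversible stationary measure for an Ising model on a tree with space-dependent couplings. The examples of Bramson and Liggett \cite{BL} on $\Z^d$ have a drift. We know of no published example with a finite local state space and non-degenerate, translation invariant, reversible rates on $\Z^d$. When the equilibrium is a product measure, a conservation law or some other degeneracy is needed, since systems with positive flip rates are then ergodic \cite{MT}.

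Several tools are borrowed. Singular solutions of elliptic systems of the form $x/|x|$ go back to De Giorgi \cite{DG} and to Giusti and Miranda \cite{GM}. Our weighted estimate is of the type studied by Cordes and Koshelev \cite{Ko}. The entropy estimates adapt \cite{HS,GPV,Ya}, and a Caccioppoli inequality for particle systems appears in \cite{GGM}. The iteration over scales is the Campanato scheme, as used in homogenization by Avellaneda and Lin \cite{AL}.

\emph{Organization of the paper.} Section \ref{sec:main} gives the definitions and the main results. Section \ref{sec:pde} studies the macroscopic equation, and Section \ref{sec:gas} realizes it by a lattice gas. Section \ref{sec:law} proves the local second law. Section \ref{sec:limit} removes the thermostats and completes the proofs.

\section{Definitions and Main Results}\label{sec:main}

Let $\Sp$ be a finite set of species and $\Omega=\{-1,1\}^{\Z^d\times\Sp}$. The spin $\sigma_x^k$ equals $1$ when a particle of species $k$ occupies the site $x$. We write $\Lambda_R=[-R,R]^d$, both for the cube and for its lattice points. For $m:\Z^d\to[-1,1]^\Sp$, let $\nu_m$ be the product measure with means $m^k(x)$. Relative entropy is denoted by $H(\cdot,\cdot)$, and by $H_\Lambda(\cdot,\cdot)$ for the marginals on $\Lambda$.

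\begin{definition}[Reversible lattice gas]
A \emph{reversible lattice gas} is a Markov process on $\Omega$ with generator
$$L=\sum_xL_x,\qquad L_xf(\sigma)=\sum_{\sigma'}c_x(\sigma,\sigma')[f(\sigma')-f(\sigma)].$$
The rates $c_x\ge0$ are translates of one another, and $c_x$ depends on and changes only the spins in $x+\Lambda_1$. They have the following properties.
\begin{enumerate}
\item Reciprocity: $c_x(\sigma,\sigma')=c_x(\sigma',\sigma)$.
\item Conservation: every jump preserves the number of particles of each species.
\item Non-degeneracy: $c_x(\sigma,\sigma')>0$ if $\sigma'$ is obtained by exchanging two unequal spins of one species, at $x$ and at a nearest neighbor of $x$.
\end{enumerate}
\end{definition}

For bounded finite range rates the process exists and has stationary measures, and $\mu$ is stationary if and only if $\mu(Lf)=0$ for all local $f$ \cite[Chapter I]{Li}.

\begin{definition}[Entropy production rate]
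For a stationary measure $\mu$, the measure on \emph{forward pairs} at $x$ is $\eta_x(d\sigma,\sigma')=\mu(d\sigma)c_x(\sigma,\sigma')$. Its image $\eta_x^-$ under $(\sigma,\sigma')\mapsto(\sigma',\sigma)$ is the measure on \emph{backward pairs}. The \emph{entropy production rate} is $e_p(\mu)=\sum_xH(\eta_x,\eta_x^-)$.
\end{definition}

The two measures have equal mass, so $e_p\ge0$. By properties 1--3, $e_p(\mu)=0$ exactly when $\mu$ is invariant under finite permutations of the spins of each species. These are the reversible measures, or canonical Gibbs measures. By de Finetti's theorem they are the mixtures of the measures $\nu_m$ with $m$ constant.

\begin{theorem}[An irreversible steady state]\label{thm:main}
There is $d_0$ such that for every $d\ge d_0$ some reversible lattice gas on $\Z^d$ has a stationary measure $\mu$ with $e_p(\mu)>0$. More precisely, there is a nonconstant $m:\R^d\to[-\frac12,\frac12]^\Sp$, homogeneous of degree zero and of class $C^4$ away from the origin, such that
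\begin{equation}\label{eq:main}
R^{-d}H_{\Lambda_R}(\mu,\nu_m)\le CR^{-3.8}\qquad(R\ge1).
\end{equation}
\end{theorem}

\begin{definition}[Thermostatted gas]
For $\kappa\in(0,1]$, the \emph{thermostatted gas} has the jumps of $L$. In addition each spin is replaced, at rate $\kappa$, by an independent sample from its law under $\nu_m$. Its generator is denoted by $L^\kappa$.
\end{definition}

Theorem \ref{thm:main} will follow from a bound that is uniform in the strength of the thermostats.

\begin{theorem}[Uniform entropy bound]\label{thm:uniform}
For the gas and the profile $m$ constructed in Section \ref{sec:gas}, every stationary measure of $L^\kappa$ satisfies \eqref{eq:main}, with $C$ independent of $\kappa$.
\end{theorem}

\section{Basic facts about the macroscopic equation}\label{sec:pde}

In this section $d\ge800$ is large and the constants $C$ do not depend on $d$. Tensors carry the Euclidean norm.

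Fix a smooth, compactly supported $\varphi:(0,\infty)\to[0,\infty)$ such that $\omega(r)=r\varphi'(r)/2$ satisfies
$$-0.01\le\omega\le1.05,\qquad|r\omega'|\le0.01,\qquad\omega(1)=1,\qquad\omega'(1)\ne0.$$
For instance, let $\omega$, as a function of $\log r$, be a wide positive bump followed by a long shallow negative one, with total integral zero. For $u\in\R^d$ put
$$P^\alpha_{ij}(u)=\omega(|u|)\frac{u_\alpha u_iu_j}{|u|^2},\qquad F(u)=\varphi(|u|)u,\qquad\iota(F)^\alpha_{ij}=\tfrac12(\delta_{\alpha i}F_j+\delta_{\alpha j}F_i).$$
We write $(\dv\dv M)^\alpha=\sum_{i,j}\partial_i\partial_jM^\alpha_{ij}$, so that $\dv\dv\iota(F)=\nabla\dv F$.

The set $\Jp$ of jump vectors consists of the vectors $\pm e_i$, with weight $w_z=1/(d+2)$, and the vectors in $\{-1,1\}^d$, with weight $w_z=2^{-d}d/(d+2)$. Let
$$\Gamma_z(u)=\frac14\left(\frac{(z\cdot u)^2}{|z|^2}-\frac{|u|^2}{d+2}\right)\varphi(|u|),\qquad\partial_z=z\cdot\nabla.$$
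The macroscopic equation is
\begin{equation}\label{eq:pde}
\partial_tu=\Delta u+\sum_zw_z\,\partial_z^2\,[(\nabla\Gamma_z)(u)].
\end{equation}

\begin{proposition}[The coefficients]\label{prop:coef}
For large $d$ we have $\nabla^2\Gamma_z\ge-\frac13I$, and
$$\sum_zw_zz_iz_j=\delta_{ij},\qquad\sum_zw_zz_iz_j\,\partial_\alpha\Gamma_z=\frac{(P+\iota(F))^\alpha_{ij}}{d+2}.$$
The Lipschitz constants of $P$ and $F$ are at most $1.82$ and $C$, respectively.
\end{proposition}

\begin{proof}
Put $r=|u|$ and $\hat u=u/r$. Write $e=z/|z|=c\hat u+sn$, where $n\perp\hat u$ is a unit vector. The Hessian of $\frac14(e\cdot u)^2\varphi$ is
$$\tfrac12\varphi\,e\otimes e+\tfrac12c^2r\omega'\,\hat u\otimes\hat u+\omega S,\qquad S=\frac14\begin{pmatrix}6c^2&4cs\\4cs&2c^2\end{pmatrix}\oplus\tfrac12c^2I,$$
where the first block of $S$ acts on the span of $\hat u$ and $n$. The corresponding block of $4S+I$ has determinant $28c^4-8c^2+1>0$. Hence $-\frac14I\le S\le3I$, and the Hessian is at least $-0.27I$. The other term of $\Gamma_z$ has Hessian $O(1/d)$.

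A direct summation gives the first identity and
$$\sum_zw_zz_iz_j\frac{(z\cdot u)^2}{|z|^2}=\frac{2u_iu_j+|u|^2\delta_{ij}}{d+2}.$$
Thus $\sum_zw_zz_iz_j\Gamma_z=\varphi u_iu_j/(2(d+2))$, and differentiation gives the second identity.

Finally $P=r\omega\,\hat u^{\otimes3}$. Its radial derivative has norm at most $1.06$, and its derivatives in unit tangential directions have norm $\sqrt3|\omega|\le1.82$. These derivatives are mutually orthogonal for an orthonormal frame containing $\hat u$. Also $F'=\varphi I+2\omega\,\hat u\otimes\hat u$.
\end{proof}

From now on $\gamma=1.85$.

\begin{proposition}[Weighted estimate]\label{prop:weight}
Let $\rho,\kappa>0$, $s(x)=(\rho^2+|x|^2)^{1/2}$ and $\|V\|^2=\iint|V|^2s^{2\gamma-d}\,dx\,dt$. Suppose that $V:\R\times\R^d\to\R^d$ satisfies
$$(\partial_t-\Delta+\kappa)V=\dv\dv M+\nabla\dv F_2+\dv F_1+F_0,$$
where all five functions are square integrable and compactly supported. Then
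$$\|V\|\le(d/\gamma+C\sqrt d)\|M\|+C\sqrt d\,\|F_2\|+C\|sF_1\|+C\|s^2F_0\|.$$
\end{proposition}

\begin{proof}
Let $\|\cdot\|_*$ be the dual norm, with weight $s^{d-2\gamma}$. Put $\mathcal L=-\partial_t-\Delta+\kappa$. Given a test function $f$, let $\phi$ be the rapidly decreasing solution of $\mathcal L\phi=f$. By duality it suffices to bound $\nabla^2\phi$, $\nabla\dv\phi$, $\nabla\phi/s$ and $\phi/s^2$ in $\|\cdot\|_*$.

For $0<b<2$ put $p=d-2-2b$ and $U=s^{-p}$. Then
$$-\Delta U=p\,s^{-p-4}(d\rho^2+2b|x|^2)\ge2bp\,s^{-2}U.$$
Let $\mathsf D\psi=U\nabla(\psi/U)=\nabla\psi+p\,s^{-2}x\,\psi$. Writing $\psi=Uv$ and integrating by parts gives
\begin{equation}\label{eq:hardy}
\iint\frac{\psi\cdot\mathcal L\psi}U\ge\iint\frac{|\mathsf D\psi|^2}U+bp\iint\frac{|\psi|^2}{s^2U}.
\end{equation}

First take $b=\gamma$ and $\psi=\phi$. The left side is at most $\|f\|_*\|\phi/s^2\|_*$. Therefore $\|\phi/s^2\|_*\le\|f\|_*/(\gamma p)$ and $\|\mathsf D\phi/s\|_*\le Cd^{-1/2}\|f\|_*$. It follows that
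$$\|\nabla\phi/s\|_*\le(1/\gamma+Cd^{-1/2})\|f\|_*.$$

Next take $b=\gamma-1$, so that $1/U$ is the dual weight. For $\psi=\dv\phi$, the left side of \eqref{eq:hardy} is $-\iint f\cdot\mathsf D\psi/U$. Hence $\|\mathsf D\psi\|_*\le\|f\|_*$ and $\|\psi/s\|_*\le Cd^{-1/2}\|f\|_*$. This gives $\|\nabla\dv\phi\|_*\le C\sqrt d\,\|f\|_*$.

For $\psi=\nabla\phi$, the left side is $-\iint f\cdot\operatorname{tr}(\mathsf D\psi)/U\le\sqrt d\,\|f\|_*\|\mathsf D\psi\|_*$. Therefore
$$\|\nabla^2\phi\|_*\le\sqrt d\,\|f\|_*+d\,\|\nabla\phi/s\|_*\le(d/\gamma+C\sqrt d)\|f\|_*.\qedhere$$
\end{proof}

\begin{proposition}[The radial solution persists]\label{prop:radial}
For large $d$, Equation \eqref{eq:pde} has a steady solution $r_0x/|x|$ on $\R^d\setminus\{0\}$, with $r_0$ close to $1$. Replace the maps $\nabla\Gamma_z$ by maps that are sufficiently close to them in $C^8(\{|u|\le2\})$ and have the same covariance under signed permutations of the coordinates. Then the new equation has a steady solution on $\R^d\setminus\{0\}$ that is homogeneous of degree zero and is as close as we wish to $r_0x/|x|$ in $C^5$ on the unit sphere.
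\end{proposition}

\begin{proof}
With $\hat x=x/|x|$ we have
$$\Delta\hat x=\nabla\dv\hat x=-(d-1)\frac{\hat x}{|x|^2},\qquad\dv\dv\hat x^{\otimes3}=(d-1)(d-2)\frac{\hat x}{|x|^2}.$$
For $u=r\hat x$, the right side of \eqref{eq:pde} is thus a nonzero constant times $\Theta(r)\hat x/|x|^2$, where
$$\Theta(r)=r\,[\,d+2+\varphi(r)-(d-2)\omega(r)\,].$$
For large $d$ this function has a simple zero $r_0$ near $1$.

Consider fields that are homogeneous of degree zero and commute with signed permutations. On the unit sphere, the right side of \eqref{eq:pde} maps such fields from $C^{5,1/2}$ to $C^{3,1/2}$. Its derivative at $r_0\hat x$ is
$$\mathcal Av=\Delta v+\frac{\dv\dv(P'v)+\nabla\dv(F'v)}{d+2}.$$
The principal symbol of $\mathcal A$ differs from that of $\Delta$ by a relative error $O(1/d)$. So $\mathcal A$ is Fredholm of index zero. By the implicit function theorem it suffices to prove that $\mathcal A$ is injective.

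Let $\mathcal Av=0$. The operator commutes with $O(d)$, and the average of $v$ over $O(d)$ is a multiple of $\hat x$. This average vanishes because $\Theta'(r_0)\ne0$. By the symmetry of $v$, it is odd and its part of degree one is a multiple of $\hat x$. Hence $v$ contains only spherical harmonics of degree at least three.

In the rest of the proof, integrals and norms are taken on the unit sphere, and $\nabla_S$, $\Delta_S$ are the spherical operators. We may integrate by parts, since $\int\dv X=0$ for every field $X$ homogeneous of degree $1-d$.

Let $\phi=|x|^{2-d}(-\Delta_S)^{-1}v$. Then $-\Delta\phi=|x|^{-d}v$. The relevant eigenvalues of $-\Delta_S$ exceed $3d$, so
$$\|\nabla\phi\|\le(\tfrac13+Cd^{-1/2})\|v\|.$$
Let $\psi$ be $\dv\phi$ or $\nabla\phi$. It is homogeneous of degree $1-d$ and contains only harmonics of degree at least two. Thus $\|\nabla_S\psi\|^2\ge2d\|\psi\|^2$, and
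$$\int\psi\cdot(-\Delta\psi)=\|\nabla_S\psi\|^2-(d-1)\|\psi\|^2\ge\tfrac12\|\nabla_S\psi\|^2.$$
Note that $\nabla(|x|^d\psi)=\hat x\psi+\nabla_S\psi$ on the sphere. After an integration by parts, the left side is therefore at most $2\|v\|\|\nabla_S\psi\|$ when $\psi=\dv\phi$, and at most $2\sqrt d\,\|v\|\|\nabla_S\psi\|$ when $\psi=\nabla\phi$. Since $\|\nabla\psi\|\le d\|\psi\|+\|\nabla_S\psi\|$, we obtain
$$\|\nabla\dv\phi\|\le C\sqrt d\,\|v\|,\qquad\|\nabla^2\phi\|\le(d/3+C\sqrt d)\|v\|.$$
Pairing $\mathcal Av=0$ with $\phi$ now gives $\|v\|^2\le(1.82/3+Cd^{-1/2})\|v\|^2$. Hence $v=0$.
\end{proof}

\section{Construction of the lattice gas}\label{sec:gas}

Let $\Sp=\{1,\dots,d\}\times\{1,\dots,N\}$. The first coordinate $\alpha(k)$ of a species $k$ is its \emph{type}. For $m\in\R^\Sp$, let $\bar m\in\R^d$ be the vector of averages over each type. We use the norm $|m|^2=N^{-1}\sum_k(m^k)^2$, so that $|\bar m|\le|m|$.

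The parameters are chosen in the following order: $d$ large, an integer $p$ large, $a>0$ small, and $N$ large. Constants may now depend on $d$. The symbol $o(1)$ refers to $N\to\infty$, uniformly in the configuration.

Let $G_z$ be the function on $\R^\Sp$ that is affine in each coordinate and equals $Na^2\Gamma_z(\bar m/a)$ on $\{-1,1\}^\Sp$. On $[-1,1]^\Sp$ it is an expectation over independent spins. Taylor's formula and the law of large numbers give there, for $k\ne l$,
\begin{equation}\label{eq:G}
\begin{aligned}
\partial_kG_z(m)&=a\,(\partial_{\alpha(k)}\Gamma_z)(\bar m/a)+o(1),\\
N\partial_k\partial_lG_z(m)&=(\partial_{\alpha(k)}\partial_{\alpha(l)}\Gamma_z)(\bar m/a)+o(1).
\end{aligned}
\end{equation}
For $m\in\R^\Sp$ and $s,s'\in\{-1,1\}^\Sp$ define
$$\Psi_z^k(m)=(1-(m^k)^2)\,\partial_kG_z(m),\qquad\Phi_z^k(s,s')=\frac{s^k+s'^k}2+(1-s^ks'^k)\,\partial_kG_z\Big(\frac{s+s'}2\Big).$$
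Since $\partial_kG_z$ does not depend on coordinate $k$, the mean of $\Phi_z$ is $m+\Psi_z(m)$ when all spins are independent with means $m$. Write
$$\Delta_zf(y)=f(y+z)+f(y-z)-2f(y),\qquad\Delta_\Jp=\sum_zw_z\Delta_z.$$

\subsection{The rates}

\begin{proposition}[Gradient rates]\label{prop:rates}
For small $a$ and large $N$ there is a reversible lattice gas, invariant under $x\mapsto-x$, with $L_x=\sum_zw_zL_x^z$. Here $L_x^z$ involves only the sites $x$ and $x\pm z$, and
\begin{equation}\label{eq:current}
L_x^z(\sigma_{x+z}-\sigma_{x-z})=\Phi_z(\sigma_{x-z},\sigma_x)-\Phi_z(\sigma_x,\sigma_{x+z}).
\end{equation}
Moreover
\begin{equation}\label{eq:gradient}
L\sigma_y=\Delta_\Jp\sigma_y+\sum_zw_z\Delta_z\psi_{z,y},
\end{equation}
where the $\psi_{z,y}$ are translates of a function of the spins in $\Lambda_1$, and $\nu_m(\psi_{z,y})=\Psi_z(m)$ for constant $m$.
\end{proposition}

\begin{proof}
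Fix $x$ and $z$, and write $s_-,s_0,s_+$ for the spins at $x-z,x,x+z$. The \emph{current} of a jump kernel is the drift that it gives to $s_+-s_-$. Put
$$\theta_\pm=\tfrac12(s_0+s_\pm),\qquad\tau=\theta_--\theta_+,\qquad\vartheta^k=1-\tfrac12s_0^k(s_-^k+s_+^k).$$
Component $k$ of the right side of \eqref{eq:current} is
\begin{equation}\label{eq:form}
\beta_k\tau^k+\vartheta^k\sum_{l\ne k}T_{kl}\tau^l,
\end{equation}
where
$$\beta_k=1-s_0^k\,[\partial_kG_z(\theta_-)+\partial_kG_z(\theta_+)],\qquad T_{kl}=\int_0^1\partial_k\partial_lG_z(\theta_++t\tau)\,dt.$$
Call a pair $(\beta,T)$ of functions of the spins \emph{admissible} if $\beta_k$ does not depend on $s_\pm^k$, and $T_{kl}=T_{lk}$ does not depend on the species $k$ and $l$. The pair above is admissible. We must produce its current from symmetric nonnegative kernels.

\emph{Elementary kernels.} For one species, let $t_\pm$ exchange $s_0$ and $s_\pm$, and define
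$$Bf=f\circ t_-+f\circ t_+,\qquad Af=\tfrac12(s_--s_0)\,f\circ t_-+\tfrac12(s_0-s_+)\,f\circ t_+.$$
The matrix $B$ is symmetric, with row sums $2$ and current $2\tau$. The matrix $A$ is antisymmetric, with row sums $\tau$ and current $2\vartheta$. Also $|A|\le B$ entrywise. Hence, for $I\subset\Sp$ and $\xi\in[-1,1]^I$, the kernel
$$W_{I,\xi}=\frac12\sum_\pm\bigotimes_{k\in I}\tfrac12(B_k\pm\xi_kA_k)$$
is symmetric and nonnegative. It remains so if $\xi$, or a nonnegative factor in front, depends on the species outside $I$.

The current of this kernel in a species $k\in I$ is
$$\frac12\sum_\pm(\tau^k\pm\xi_k\vartheta^k)\prod_{l\in I\setminus\{k\}}(1\pm\xi_l\tau^l/2).$$
Put $\Pi_J(t)=\frac12\sum_\pm\prod_{j\in J}(1\pm t\xi_j\tau^j/2)$. Writing the odd part of the product as the integral of its derivative in $t$, we see that the current has the form \eqref{eq:form}, with the admissible pair
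\begin{equation}\label{eq:pair}
\beta_k=\Pi_{I\setminus\{k\}}(1),\qquad T_{kl}=\frac{\xi_k\xi_l}2\int_0^1\Pi_{I\setminus\{k,l\}}(t)\,dt\qquad(k,l\in I).
\end{equation}

We claim that any admissible pair with
\begin{equation}\label{eq:dominant}
\beta_k-2\sum_{l\ne k}|T_{kl}|\ge\tfrac14\quad\text{for all }k
\end{equation}
can be realized. For each $I=\{k,l\}$, use $W_{I,\xi}$ with $\xi=(1,\operatorname{sgn}T_{kl})$ at rate $2|T_{kl}|$. By \eqref{eq:pair} this produces $T_{kl}$ and uses up $2|T_{kl}|$ of $\beta_k$ and of $\beta_l$. Next use $B_k$ at rate $1/8$, which also ensures non-degeneracy. The rest of $\beta_k$ is nonnegative and independent of $s_\pm^k$. It is supplied by the exchange of $s_-^k$ and $s_+^k$, whose current is $4\tau^k$. This proves the claim.

\emph{Collective jumps.} Our pair need not satisfy \eqref{eq:dominant}, so we first realize most of it by jumps of many species. Let
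$$E(u,u')=\int_0^1\nabla^2\Gamma_z\big((u+t(u'-u))/a\big)\,dt.$$
By \eqref{eq:G}, $NT_{kl}=E_{\alpha(k)\alpha(l)}(\bar\theta_+,\bar\theta_-)+o(1)$. We have $E\ge-\frac13I$. Since $\Gamma_z$ has compact support, we also have $|E|\le C\min(1,a/|u-u'|)$.

Choose a continuous $\varsigma(u,u')\in[0,1]$ that equals $1$ for $|u-u'|\le\sqrt a$ and $0$ for $|u-u'|\ge2\sqrt a$. Let $\zeta_1,\dots,\zeta_d$ be the columns of $(\varsigma(E+\frac13I))^{1/2}$. They are continuous and bounded by a constant $C_1$ independent of $a$. Moreover
$$E=\sum_j\zeta_j\otimes\zeta_j-\tfrac13\varsigma I+O(\sqrt a).$$
For each $j$, and each set $I$ containing $p$ species of every type, use $W_{I,\xi}$ at rate $2C_1^2Np^{-2}\binom Np^{-d}$, with $\xi_k=\zeta_j^{\alpha(k)}/C_1$. Here $\zeta_j$ is evaluated at $(\bar\theta_+,\bar\theta_-)$ after the spins of the species in $I$ have been set to zero. This changes its value by $o(1)$.

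Average \eqref{eq:pair} over the sets $I$ containing $k$, or containing $k$ and $l$. As $N\to\infty$, sampling without replacement becomes independent sampling. Each average of $\Pi$ is therefore, up to $o(1)$,
$$\frac12\sum_\pm\prod_\alpha\big(1\pm t\zeta_j^\alpha\bar\tau^\alpha/(2C_1)\big)^{p_\alpha},\qquad p-2\le p_\alpha\le p.$$
This equals $1+O_p(\sqrt a)$, because $\zeta_j=0$ unless $|\bar\tau|\le2\sqrt a$. A fraction $p/N$ of the sets contains $k$, and a fraction $(p/N)^2(1+O(1/p))$ contains both $k$ and $l$. The collective jumps thus realize an admissible pair $(\beta',T')$ with
$$\beta'_k=O(1/p),\qquad NT'_{kl}=\sum_j\zeta_j^{\alpha(k)}\zeta_j^{\alpha(l)}+O(1/p)+O_p(\sqrt a)+o(1).$$
Consequently $\beta_k-\beta_k'\ge1-\epsilon$ and $\sum_l|T_{kl}-T'_{kl}|\le\frac13+\epsilon$, where $\epsilon$ is as small as we wish. The difference of the two pairs satisfies \eqref{eq:dominant}, and \eqref{eq:current} follows. Since $G_{-z}=G_z$, we can take $L_x^{-z}$ to be the mirror image of $L_x^z$.

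\emph{The gradient form.} Let $r_{z,x}=\frac12L_x^z(\sigma_{x+z}+\sigma_{x-z})$. For any function $f$ on $\Z^d$, conservation gives
\begin{equation}\label{eq:linear}
L_x^z\sum_yf(y)\sigma_y=\frac{f(x+z)-f(x-z)}2\,L_x^z(\sigma_{x+z}-\sigma_{x-z})+r_{z,x}\,\Delta_zf(x).
\end{equation}
Take $f$ finitely supported, insert \eqref{eq:current} and sum by parts in $x$. This gives \eqref{eq:gradient} with
$$\psi_{z,x}=\tfrac12[\Phi_z(\sigma_{x-z},\sigma_x)+\Phi_z(\sigma_x,\sigma_{x+z})]+r_{z,x}-\sigma_x.$$
For constant $m$, reciprocity and conservation give $\nu_m(r_{z,x})=0$.
\end{proof}

\subsection{The profile}

\begin{proposition}[Reference profile]\label{prop:profile}
For small $a$ and large $N$ there is a profile $m$ as in Theorem \ref{thm:main} with the following properties.
\begin{enumerate}
\item The drift $b_y=\nu_m(L\sigma_y)$ satisfies $|b_y|\le C(1+|y|)^{-4}$.
\item Let $x\ne0$, and let $m(x)+\delta$ lie in a fixed small neighborhood of $[-1,1]^\Sp$. Then
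$$\sum_zw_z\,z\otimes z\,[\Psi_z^k(m(x)+\delta)-\Psi_z^k(m(x))]=\frac{(M_1+\iota(M_2))^{\alpha(k)}}{d+2}+M_3^k.$$
Here $|M_1|\le1.82|\delta|$, $|M_2|\le C_0|\delta|$ with $C_0$ independent of $d$, and $N^{-1}\sum_k|M_3^k|^2\le d^{-4}|\delta|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Evaluate $G_z$ at the point with coordinates $m^k=au^{\alpha(k)}$. As a function of $au$, the result is $Na^2$ times a Bernstein polynomial of $\Gamma_z(\cdot/a)$. Bernstein polynomials of a smooth function converge with all their derivatives. Hence $a^{-1}\Psi^k_z$, as a function of $u$, tends to $\partial_{\alpha(k)}\Gamma_z$ in $C^8(\{|u|\le2\})$ as $N\to\infty$ and then $a\to0$. These maps are covariant under signed permutations. Proposition \ref{prop:radial} therefore gives $u_*$, close to $r_0x/|x|$, such that $m^k=au_*^{\alpha(k)}$ solves
\begin{equation}\label{eq:steady}
\Delta m+\sum_zw_z\partial_z^2\Psi_z(m)=0\qquad(x\ne0).
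\end{equation}
We set $m(0)=0$. Homogeneity gives $|\nabla^jm|\le C|x|^{-j}$ for $j\le4$.

The drift $b_y$ is a polynomial in the values $m(y+v)$, $v\in\Lambda_2$. For large $|y|$, let $b_y(t)$ be the same polynomial in the values $m(y+tv)$. Reflection invariance makes it even in $t$. By \eqref{eq:gradient}, $b_y(0)=0$ and the coefficient of $t^2$ is the left side of \eqref{eq:steady}. The fourth derivative is $O(|y|^{-4})$ for $|t|\le1$. This proves the first property.

For the second, let $m'=m(x)+\delta$ lie in the cube. Both $m^k(x)$ and $\partial_kG_z$ are $O(a)$. Hence
$$\Psi_z^k(m')-\Psi_z^k(m(x))=(1+O(a^2))\,[\partial_kG_z(m')-\partial_kG_z(m(x))]+O(a)|\delta^k|.$$
By the second line of \eqref{eq:G}, the bracket equals
$$a\,[(\partial_{\alpha(k)}\Gamma_z)(\bar m'/a)-(\partial_{\alpha(k)}\Gamma_z)(\bar m(x)/a)]+o(1)|\delta|+O(1/N)|\delta^k|.$$
Proposition \ref{prop:coef} now gives the assertion on the cube, with room to spare in the bound for $M_3$. It extends to a neighborhood by continuity, since $|\delta|$ is bounded below when $m'$ is outside the cube.
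\end{proof}

\section{The second law in a box}\label{sec:law}

The gas and the profile are now fixed. We write $\nu=\nu_m$ and $\tilde\sigma=\sigma-m$. Let $\mu$ be stationary for $L^\kappa$. Because of the thermostats, its finite marginals are positive. Constants may depend on the gas but not on $\kappa$ or $\mu$.

Throughout, $R$ is large and $\ell$ is an integer with $R^{1/200}\le\ell\le R^{1/50}$. Thus $\ell^{-d}\le R^{-4}$. A point is \emph{far} if $|x|\ge\sqrt R$. Within distance $C\ell$ of a far point, $m$ varies by $O(\ell^{-1})$. The other points make up a fraction $O(R^{-4})$ of $\Lambda_R$.

The letters $i,j$ now label spins, that is, pairs of a site and a species. For a finite set $A$ of spins, let $g_A$ be the square root of the density of $\mu$ with respect to $\nu$ on $A$. With norms in $L^2(\nu)$, put
$$\G_i(A)=\|g_A(\sigma^i)-g_A(\sigma)\|^2,\qquad\D_{ij}(A)=\|g_A(\sigma^{ij})-g_A(\sigma)\|^2.$$
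Here $\sigma^i$ has the spin $i\in A$ flipped, and $\sigma^{ij}$ has the spins $i,j\in A$, of the same species, exchanged. Both quantities increase with $A$, because $(s,t)\mapsto(\sqrt s-\sqrt t)^2$ is convex. Define
$$h(R)=R^{-d}H_{\Lambda_R}(\mu,\nu),\qquad D(R)=R^{-d}\sum\D_{ij}(\Lambda_R),\qquad Z(R)=h(R)+R^{1/50}D(R),$$
where the sum is over pairs at nearest neighbor sites. The functions $h$ and $D$ are bounded, and $R^dh(R)$ and $R^dD(R)$ are nondecreasing. We also abbreviate
$$\Err(R)=\ell^2D(2R)+\ell^{-2}h(2R)+R^{-4}.$$

Let $\chi$ be the convolution of the indicator of $\Lambda_{1/2}$ with a smooth probability density supported in $\Lambda_{1/2}$. Put $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. Then $\sum_y\chi_\ell(x-y)=1$ for every $x\in\R^d$. The coarse-grained deviation from the profile and its mean square are
$$\delta(x)=\sum_y\chi_\ell(x-y)\tilde\sigma_y,\qquad Y(R)=R^{-d}\int_{\Lambda_R}\mu(|\delta(x)|^2)\,dx.$$

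\subsection{Local equilibrium}

We use two standard estimates. A \emph{centered field} at $x$ is a sum $X=\ell^{-d}\sum_{y\in x+\Lambda_{6\ell}}X_y$, where $|X_y|\le C$, $\nu(X_y)=0$, and $X_y$ depends only on the spins in $y+\Lambda_1$. Hoeffding's inequality gives $\nu(\exp(c\ell^dX^2))\le2$. By the entropy inequality,
\begin{equation}\label{eq:field}
\mu(X^2)\le CH_x,\qquad H_x:=\ell^{-d}\big(1+H_{x+\Lambda_{7\ell}}(\mu,\nu)\big).
\end{equation}
Relative entropy with respect to a product measure is superadditive. So the average of $H_x$ over $\Lambda_R$ is at most $C(h(2R)+R^{-4})$. In particular
\begin{equation}\label{eq:Y}
Y(R)\le C(h(2R)+R^{-4}).
\end{equation}

For the second estimate, let
$$d_y=\ell^{-d}\sum_k\sum_{v\in y+\Lambda_{6\ell}}\D_{(y,k),(v,k)}(\Lambda_{2R}).$$
Each of these exchanges is a product of at most $C\ell$ nearest neighbor exchanges, along paths that we choose in a translation invariant way. If $|y|\ge\sqrt R/2$, each step changes the $\nu$-weight by a factor $1+O(R^{-1/2})$. The Cauchy--Schwarz inequality then gives
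\begin{equation}\label{eq:moving}
R^{-d}\sum_{y\in\Lambda_{R+2\ell}}d_y\le C(\ell^2D(2R)+R^{-4}).
\end{equation}

\begin{proposition}[Resampling one spin]\label{prop:spin}
There are numbers $q_y$, $y\in\Lambda_R$, with the following property. Suppose that $A\subset\Lambda_{2R}\times\Sp$ contains a spin $i$ at $y$ and avoids one of the $2d$ cubes $y\pm4\ell e_n+\Lambda_{2\ell}$. Then $\G_i(A)\le q_y$. The average $Q(R)=R^{-d}\sum_yq_y$ satisfies
$$h(R)\le CQ(R),\qquad Q(R)\le C(Y(2R)+\Err(R)).$$
\end{proposition}

\begin{proof}
If $y$ is not far, take $q_y$ to be a large constant. Otherwise let $x'\in\R^d$ be within distance one of the center of a cube avoided by $A$. Let $j$ run over the spins of the same species $k$ as $i$, with weights $\chi_j=\chi_\ell(x'-v)$, where $v$ is the site of $j$.

Let $f=g_{\Lambda_{2R}}^2$. Condition on the spins of $A\setminus\{i\}$, and put
$$f_\pm=\nu(f\mid\sigma_i=\pm1),\qquad f_\pm^j=\nu(f\mid\sigma_i=\pm1,\ \sigma_j=\mp1).$$
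Then $\G_i(A)=\|\sqrt{f_+}-\sqrt{f_-}\|^2$. By convexity,
$$\Big\|\Big(\sum_j\chi_jf_+^j\Big)^{1/2}-\Big(\sum_j\chi_jf_-^j\Big)^{1/2}\Big\|^2\le C\sum_j\chi_j\D_{ij}(\Lambda_{2R})\le Cd_y.$$
On the other hand,
$$\sum_j\chi_jf_\pm^j=\nu\big(f(1\mp X_\pm)\mid\sigma_i=\pm1\big),\qquad X_\pm=\sum_j\chi_j\frac{\tilde\sigma_j}{1\mp m_j}.$$
Convexity and $(1-\sqrt{1+t})^2\le t^2$ show that the square root of this sum is within $C\mu(X_\pm^2)^{1/2}$ of $\sqrt{f_\pm}$ in $L^2(\nu)$.

Now $X_\pm$ is $\delta^k(x')/(1\mp m^k(x'))$ plus $\ell^{-1}$ times a centered field. Thus
$$\G_i(A)\le C\big(d_y+\mu(|\delta(x')|^2)+\ell^{-2}H_y\big).$$
Define $q_y$ by averaging the right side over $x'$ and summing over the $2d$ cubes. The bound for $Q$ follows from \eqref{eq:field} and \eqref{eq:moving}.

Finally, order the spins of $\Lambda_R$ so that the first coordinate is nondecreasing. Let $A_i$ consist of $i$ and its predecessors. It avoids the cube in the direction $e_1$. The chain rule for entropy and the logarithmic Sobolev inequality on two points give
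\begin{equation}\label{eq:chain}
H_{\Lambda_R}(\mu,\nu)\le C\sum_i\G_i(A_i),
\end{equation}
and hence $h(R)\le CQ(R)$.
\end{proof}

\begin{proposition}[Replacement]\label{prop:replace}
Let $\tilde\psi_{z,y}=\psi_{z,y}-\nu(\psi_{z,y})$ and
$$E_z(x)=\sum_y\chi_\ell(x-y)\tilde\psi_{z,y}-\big[\Psi_z(m(x)+\delta(x))-\Psi_z(m(x))\big].$$
Then $R^{-d}\int_{\Lambda_R}\mu(|E_z(x)|^2)\,dx\le C\Err(R)$.
\end{proposition}

\begin{proof}
Since $E_z$ is bounded, we may assume that $x$ is far. Write $\chi_y=\chi_\ell(x-y)$.

Expand $\tilde\psi_{z,y}$ in the monomials $\tilde\sigma_{y+A}=\prod_{i\in y+A}\tilde\sigma_i$, with $\emptyset\ne A\subset\Lambda_1\times\Sp$. The coefficients are polynomials in the means near $y$. Replacing these means by $m(x)$ changes $E_z$ by $\ell^{-1}$ times a centered field. If we then replace every factor $\tilde\sigma_i$ of species $k$ by $\delta^k(x)$, the expansion becomes $\Psi_z(m(x)+\delta(x))-\Psi_z(m(x))$.

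We replace one factor at a time. Let $A=A'\cup\{(s,k)\}$, with $(s,k)\notin A'$. It suffices to bound
$$W=\sum_{y,v}\chi_y\chi_v\,\tilde\sigma_{y+A'}(\tilde\sigma_i-\tilde\sigma_j),\qquad i=(y+s,k),\quad j=(v,k).$$
The terms with $j\in y+A$ have total weight $O(\ell^{-d})$. For any other term, let $\mathbb E_{ij}$ be the conditional expectation under $\nu$ given $\sigma_i+\sigma_j$ and all the other spins. Write
$$\tilde\sigma_i-\tilde\sigma_j=p_{ij}+r_{ij},\qquad r_{ij}=\mathbb E_{ij}(\tilde\sigma_i-\tilde\sigma_j).$$

The function $r_{ij}$ has $\nu$-mean zero and size $O(|m_i-m_j|)=O(\ell^{-1})$. It is therefore a combination of $\tilde\sigma_i$, $\tilde\sigma_j$ and $\tilde\sigma_i\tilde\sigma_j$ with coefficients $O(\ell^{-1})$. Sum the first kind of term over $y$ with $v$ fixed, and the other two kinds over $v$ with $y$ fixed. By \eqref{eq:field}, the contribution of the $r_{ij}$ to $W$ has norm at most $C\ell^{-1}H_x^{1/2}$ in $L^2(\mu)$.

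For the remaining part, note that $W-\mathbb E_{ij}W=O(\ell^{-d})$. Put $g=g_{\Lambda_{2R}}$ and $\Xi=\tilde\sigma_{y+A'}\mathbb E_{ij}W$. Since $\mathbb E_{ij}p_{ij}=0$,
$$\mu(\Xi p_{ij})=\nu\big((g^2-(\mathbb E_{ij}g)^2)\,\Xi p_{ij}\big)\le C\D_{ij}(\Lambda_{2R})^{1/2}\mu(\Xi^2)^{1/2}.$$
Multiply the expansion of $W$ by $W$, integrate, and use these bounds. We obtain
$$\mu(W^2)\le C\Big(\sum_y\chi_yd_{y+s}+\ell^{-2}H_x+\ell^{-d}\Big).$$
Averaging over $x$ and using \eqref{eq:moving} completes the proof.
\end{proof}

\subsection{The Clausius relation}

Let $\lambda^k=\operatorname{artanh}m^k$ be the chemical potential. By reciprocity, under $\nu$ the ratio of the backward to the forward weight of a jump at $x$ is $e^S$, where
$$S=\sum_y\lambda(y)\cdot(\sigma_y'-\sigma_y).$$
This is the analogue of heat divided by temperature in \cite{CF}. Conservation gives $|S|\le C(1+|x|)^{-1}$. The next proposition bounds the dissipation relative to $\nu$ by such terms and by the flux through the boundary.

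\begin{proposition}[Local second law]\label{prop:law}
For large $R$,
$$\kappa h(R)+D(R)\le C\big(R^{-1/25}Z(8R)+R^{-4+1/25}\big).$$
\end{proposition}

\begin{proof}
Take $\ell=\lceil R^{1/100}\rceil$, and use the numbers $q_y$ for the box $\Lambda_{2R}$. Let $f$ be a function of the spins in a cube of bounded size. The Poincar\'e inequality for $\nu$ and Proposition \ref{prop:spin} give
\begin{equation}\label{eq:local}
|\mu(f)-\nu(f)|\le C\|f\|_\infty\sum_yq_y^{1/2},
\end{equation}
where $y$ runs over that cube.

Let $R+1\le n\le2R-2$, $\Lambda=\Lambda_n$ and $g=g_\Lambda$. Stationarity and $\log t\le t-1$ give
$$0=\mu(L^\kappa\log g)\le\mu(L^\kappa g/g).$$
Each thermostat satisfies reciprocity with respect to $\nu$. Together they contribute at most $-c\kappa\sum_i\G_i(\Lambda)$ to the right side.

For every $x$, reciprocity gives
\begin{equation}\label{eq:clausius}
\nu(gL_xg)=-\frac12\,\nu\Big(\sum_{\sigma'}c_x(\sigma,\sigma')[g(\sigma')-g(\sigma)]^2\Big)+\frac12\,\nu(g^2V_x),
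\end{equation}
where $V_x=\sum_{\sigma'}c_x(\sigma,\sigma')(e^S-1)$ has $\nu$-mean zero.

\emph{Interior terms.} If $x+\Lambda_1\subset\Lambda$, then $\mu(L_xg/g)$ equals \eqref{eq:clausius}. By non-degeneracy and monotonicity, the first terms of \eqref{eq:clausius} add up to at most $-cR^dD(R)$. The second term is $\frac12(\mu-\nu)(V_x)$, and
$$V_x=L_x\sum_y\lambda(y)\cdot\sigma_y+O((1+|x|)^{-2}).$$
Use \eqref{eq:linear} and \eqref{eq:current}, and sum by parts over the interior points $x$. The sum of the $V_x$ becomes a sum of local functions. Their size is $O((1+|x|)^{-2})$ in the interior and $O(R^{-1})$ in the layer $\partial_n=\Lambda_{n+2}\setminus\Lambda_{n-3}$. We apply \eqref{eq:local} to each of them.

\emph{Boundary terms.} Suppose that $x+\Lambda_1$ meets both $\Lambda$ and its complement. Let $A=\Lambda\cup(x+\Lambda_1)$ and $G=g_A$. Then
$$\mu(L_xg/g)=\nu(gL_xg)+\nu\Big((G-g)\,\frac{G+g}g\,L_xg\Big).$$
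By \eqref{eq:clausius}, the first term is at most $\frac12(\mu-\nu)(\nu(V_x\mid\Lambda))$. The function here is local and of size $O(R^{-1})$, so \eqref{eq:local} applies.

For the second term, $g^2=\nu(G^2\mid\Lambda)$ gives $G\le Cg$. Both $\|G-g\|^2$ and $\|L_xg\|^2$ are at most $C\sum_i\G_i(A)$, where $i$ runs over the spins in $x+\Lambda_1$. Each of these spins is next to a face of $\Lambda$, and $A$ avoids the cube in the outward direction. By Proposition \ref{prop:spin}, the second term is at most $C\sum_{y\in x+\Lambda_1}q_y$.

Collecting the terms, and using \eqref{eq:chain} for the thermostats, we get
$$R^d(\kappa h(R)+D(R))\le C\sum_{y\in\Lambda_{2R}}\frac{q_y^{1/2}}{(1+|y|)^2}+C\sum_{y\in\partial_n}\big(R^{-1}q_y^{1/2}+q_y\big).$$
Average over $n$ and apply the Cauchy--Schwarz inequality. This yields
$$\kappa h(R)+D(R)\le C\big(R^{-2}Q(2R)^{1/2}+R^{-1}Q(2R)\big).$$
By Proposition \ref{prop:spin} and \eqref{eq:Y}, $Q(2R)\le C(Z(8R)+R^{-4})$. The inequality $2R^{-2}Q^{1/2}\le R^{-1/25}Q+R^{-4+1/25}$ concludes the proof.
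\end{proof}

\section{Removing the thermostats}\label{sec:limit}

It remains to bound the coarse-grained deviation at one scale by the entropy at a larger scale.

\begin{proposition}[One step inward]\label{prop:step}
Let $K\ge2\sqrt d$, let $\rho$ be large depending on $K$, and put $\ell=\lceil\rho^{1/100}\rceil$. Then
$$Y(2\rho)\le CK^{2\gamma}h(4K\rho)+C_K\Err(2K\rho),$$
where $C$ does not depend on $K$.
\end{proposition}

\begin{proof}
Put $R=2K\rho$. Run the stationary thermostatted process for all real times, and write $d\sigma=L^\kappa\sigma\,dt+d\mathcal M$, with $\mathcal M$ a martingale. Define
$$\zeta(t)=\int_{-\infty}^te^{(t-s)(\Delta_\Jp-\kappa)}\,d\mathcal M(s).$$
For a finitely supported $f$, put $f_s=e^{s(\Delta_\Jp-\kappa)}f$. The jumps of $L$ are conservative, so they see only the lattice gradient of $f_s$. With norms in $\ell^2(\Z^d)$, the energy identity for the heat equation gives
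\begin{equation}\label{eq:noise}
\mathbb E\Big|\sum_yf(y)\zeta_y\Big|^2\le C\int_0^\infty\big(\|\nabla f_s\|^2+\kappa\|f_s\|^2\big)\,ds\le C\|f\|^2.
\end{equation}
By \eqref{eq:gradient}, the difference $v=\tilde\sigma-\zeta$ satisfies
$$\partial_tv=(\Delta_\Jp-\kappa)v+\sum_zw_z\Delta_z\tilde\psi_z+b.$$

Let $V(x)=\sum_y\chi_\ell(x-y)v_y$ and $\beta(x)=\sum_y\chi_\ell(x-y)b_y$. By \eqref{eq:noise}, $\mathbb E|V-\delta|^2\le C\ell^{-d}$. Also
$$\Delta_z\chi_\ell=\partial_z^2\chi_\ell^z,\qquad\chi_\ell^z=\int_{-1}^1(1-|s|)\,\chi_\ell(\cdot+sz)\,ds=\chi_\ell+O(\ell^{-d-1}).$$
We therefore obtain the continuum equation
\begin{equation}\label{eq:V}
(\partial_t-\Delta+\kappa)V=\dv\dv(M+E)+\beta.
\end{equation}
At far points, $M$ is the tensor in part 2 of Proposition \ref{prop:profile}, evaluated at $\delta=\delta(x)$. That part applies because $m(x)+\delta(x)$ is within $O(\ell^{-1})$ of $[-1,1]^\Sp$. At other points we put $M=0$.

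The error $E$ collects three kinds of terms: the errors $E_z$, the terms with kernel $\chi_\ell^z-\chi_\ell$, and a bounded term at points that are not far. Proposition \ref{prop:replace}, \eqref{eq:field} and \eqref{eq:noise} give
$$R^{-d}\int_{\Lambda_R}\mathbb E|E|^2\,dx\le C\Err(R).$$

Let $\theta(x)$ be a smooth cutoff, equal to $1$ for $|x|\le K\rho$ and to $0$ for $|x|\ge2K\rho$, with $|\nabla^j\theta|\le C(K\rho)^{-j}$. The product $\theta V$ satisfies \eqref{eq:V} with $\theta M$, $\theta E$ and $\theta\beta$ on the right, plus terms $\dv F_1+F_0$. These are supported in the annulus $\mathcal R=\{K\rho\le|x|\le2K\rho\}$. With $s=(\rho^2+|x|^2)^{1/2}$,
$$s|F_1|+s^2|F_0|\le C(|V|+|\delta|+|E|).$$

Multiply also by a cutoff in time at scale $T$. Apply Proposition \ref{prop:weight} to each of the $N$ fields $(V^{(\alpha,n)})_{\alpha\le d}$, and take the mean square over $n$ and over the randomness. Divide by $T^{1/2}$ and let $T\to\infty$. By stationarity, the term with the derivative of the time cutoff disappears. In the norm $\|X\|_w^2=\int\mathbb E|X|^2s^{2\gamma-d}dx$, we get
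$$\|\theta V\|_w\le\varrho\,\|\theta\delta\|_w+C\|\theta E\|_w+C\|s^2\theta\beta\|_w+C\big\|1_{\mathcal R}(|V|+|\delta|+|E|)\big\|_w.$$
By Proposition \ref{prop:profile},
$$\varrho=\Big(\frac d\gamma+C\sqrt d\Big)\Big(\frac{1.82}{d+2}+\frac1{d^2}\Big)+\frac{CC_0\sqrt d}{d+2},$$
and the constants in this formula do not depend on $d$. Thus $\varrho\to1.82/1.85<1$ as $d\to\infty$. We choose $d_0$ so that $\varrho<1$ for $d\ge d_0$.

Replace $V$ by $\delta$, at a mean square cost $C\ell^{-d}$, and absorb the first term on the right. Part 1 of Proposition \ref{prop:profile} gives $\|s^2\theta\beta\|_w^2\le C_K\rho^{2\gamma-4}$. Hence
$$\|\theta\delta\|_w^2\le C(K\rho)^{2\gamma}Y(R)+C_K\rho^{2\gamma}\Err(R).$$
The left side is at least $c\rho^{2\gamma}Y(2\rho)$, and \eqref{eq:Y} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We first obtain a bound that depends on $\kappa$. Proposition \ref{prop:law} gives
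$$Z(R)\le C_\kappa\big(R^{-1/50}Z(8R)+R^{-3.9}\big).$$
Also $Z(R)\le CR^{1/50}$. Once $R$ is so large that $C_\kappa R^{-1/50}\le\frac12$, iteration gives $Z(R)\le2C_\kappa R^{-3.9}$. In particular
\begin{equation}\label{eq:finite}
\sup_{R\ge1}R^{3.8}Z(R)<\infty.
\end{equation}

The remaining constants do not depend on $\kappa$. By Proposition \ref{prop:law},
\begin{equation}\label{eq:D}
R^{1/50}D(R)\le C\big(R^{-1/50}Z(8R)+R^{-3.9}\big).
\end{equation}
Take $K$, $\rho$ and $\ell$ as in Proposition \ref{prop:step}. That proposition and Proposition \ref{prop:spin} give
$$h(\rho)\le CK^{2\gamma}h(4K\rho)+C_K\big(\Err(2K\rho)+\Err(\rho)\big).$$
Use \eqref{eq:D} for $\rho^{1/50}D(\rho)$ and for the terms $\ell^2D$ in the errors. Since $R^dZ(R)$ is nondecreasing and $2\gamma=3.7$, we find
$$Z(\rho)\le\big(C_2K^{3.7}+C_K\rho^{-1/50}\big)Z(32K\rho)+C_K\rho^{-3.9},$$
where $C_2$ does not depend on $K$.

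Choose $K$ with $2C_2K^{3.7}(32K)^{-3.8}\le\frac12$. Then choose $\rho_0$ so large that the preceding estimates hold for $\rho\ge\rho_0$ and $C_K\rho_0^{-1/50}\le C_2K^{3.7}$. The number $\Sigma=\sup_{\rho\ge\rho_0}\rho^{3.8}Z(\rho)$ satisfies $\Sigma\le\frac12\Sigma+C_K$. It is finite by \eqref{eq:finite}, so $\Sigma\le2C_K$. Since $h$ is bounded on $[1,\rho_0]$, this proves \eqref{eq:main} uniformly in $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a stationary measure $\mu_\kappa$ of $L^\kappa$ for each $\kappa$. Let $\mu$ be a weak limit along a sequence $\kappa\to0$. For local $f$, the function $Lf$ is local and $L^\kappa f\to Lf$ uniformly. Hence $\mu(Lf)=0$, and $\mu$ is stationary for the reversible gas. Relative entropy in a finite box is continuous, so Theorem \ref{thm:uniform} gives \eqref{eq:main}.

By superadditivity and Pinsker's inequality,
$$R^{-d}\sum_{x\in\Lambda_R}|\mu(\sigma_x)-m(x)|^2\le CR^{-3.8}\longrightarrow0.$$
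The profile $m$ is nonconstant, homogeneous of degree zero and continuous away from the origin. So $\mu(\sigma_x)$ cannot be independent of $x$. Thus $\mu$ is not invariant under permutations of the sites, and $e_p(\mu)>0$.
\end{proof}

\end{document}
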